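\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcounter{nn}[section]
\renewcommand{\thenn}{\thesection.\arabic{nn}}
\newenvironment{nn}{\par\medskip\noindent\refstepcounter{nn}\textbf{\thenn.}\ }{\par}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\T}{\mathbf T}
\newcommand{\dets}{\det\nolimits^{*}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Heat kernels, anharmonic crystals and the universality\\ of regularized determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The number of spanning trees of a graph is given by a Gaussian integral. Replacing the quadratic interaction by a convex function $V$ gives the partition function of the anharmonic crystal, for which no exact formula is available. We determine its asymptotic expansion, through the constant term, on degenerating discrete tori of every dimension $d\geq2$ and on square-tiled surfaces of every genus. The interaction need not be close to a quadratic one; for instance, $V(z)=z^2+\lambda z^4$ is allowed for all $\lambda\geq 0$. Apart from local terms, the geometry enters through the zeta-regularized determinant of the limiting space, with an exponent independent of $V$. In dimension two this proves, for these non-integrable models, the finite-size predictions of conformal field theory: the modular invariant partition function of the torus, the Cardy--Peschel logarithm at cones and corners, and the conformal spectrum of the transfer operator, with central charge one. The proof interpolates by means of the heat kernel. Small times give a local contribution, and large times a Gaussian one.
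\end{abstract}

\section{Introduction}

\begin{nn}
Let $G$ be a finite connected graph with $|G|$ vertices and let $V$ be an even function. Fix a vertex $o$, put $\phi(o)=0$, and consider
$$
Z_G(V)=\int\exp\Big(-\sum_{\text{edges }xy}V(\phi(x)-\phi(y))\Big)\prod_{x\neq o}d\phi(x).
$$
The integral does not depend on $o$. If $\tau(G)$ is the number of spanning trees, Kirchhoff's theorem says that
\begin{equation}\label{kirchhoff}
Z_G(az^2/2)=(2\pi/a)^{(|G|-1)/2}\,\tau(G)^{-1/2}.
\end{equation}
Chinta, Jorgenson and Karlsson \cite{CJK1} found the asymptotics of $\tau(G)$ for discrete tori in all dimensions. The constant term is the zeta-regularized determinant of the limiting real torus. For $d=2$ it is expressed by Dedekind's eta function, as in the work of Duplantier and David \cite{DD}.

Physicists study this term because they expect it to be universal. The leading term of $\log Z_G(V)$ depends on all the details of $V$, but the same determinant should appear in the constant term when $V$ is not quadratic, although $Z_G(V)$ is then no longer the determinant of anything. The purpose of this article is to prove that it does.

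We assume throughout that $V$ is even, of class $C^3$, and that for some $q\geq2$ and $C>0$
\begin{equation}\label{hyp}
C^{-1}(1+|z|)^{q-2}\leq V''(z)\leq C(1+|z|)^{q-2},\qquad |V'''(z)|\leq C(1+|z|)^C .
\end{equation}
This covers every even polynomial with $V''>0$, and the dipole gas potential $z^2/2-\lambda\cos z$ for $|\lambda|<1$.
\end{nn}

\begin{nn}\label{summary}
\textbf{Statement of the results.} For $A\in{\rm GL}_d(\R)$ let $\dets\Delta_A$ be the zeta-regularized product of the non-zero eigenvalues of the Laplacian on $A\Z^d\backslash\R^d$. We write
$$
\epsilon(N)=\exp\big(-c(\log N)^{2/q}\big),
$$
where $c>0$ may change from one occurrence to the next. For $q=2$ this is a negative power of $N$.

\medskip\noindent
\textbf{Main Theorem.} \emph{Let $d\geq2$. There are constants $\sigma,\kappa\in\R$ and $a>0$, depending only on $V$ and $d$, with the following property. Let $B(N)$ be integer matrices with $B(N)/N\to A\in{\rm GL}_d(\R)$, and let $G_N$ be the discrete torus $B(N)\Z^d\backslash\Z^d$. Then, as $N\to\infty$,}
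\begin{equation}\label{main1}
\log Z_{G_N}(V)+\tfrac12\log\tau(G_N)=\kappa|G_N|+\tfrac12\log\frac a{2\pi}+O(\epsilon(N)),
\end{equation}
\emph{and}
\begin{equation}\label{main2}
\log Z_{G_N}(V)=-\sigma|G_N|+\tfrac12\log\frac{a|G_N|}{2\pi N^2}-\tfrac12\log\dets\Delta_A+o(1).
\end{equation}

The constant $a$ is the stiffness of the crystal (Remark \ref{stiff}). When $d=2$ and the limiting torus is similar to $\mathbf C/(\Z+z\Z)$, with ${\rm Im}\,z>0$, formula (\ref{main2}) reads
\begin{equation}\label{eta}
e^{\sigma|G_N|}Z_{G_N}(V)\longrightarrow\sqrt{\frac a{2\pi}}\;\frac1{\sqrt{{\rm Im}\,z}\;|\eta(z)|^2}.
\end{equation}

In dimension two we prove two further theorems, in which $\sigma$ and $a$ are the same constants. A \emph{square-tiled surface} $\Sigma$ is a compact connected oriented surface obtained from finitely many unit squares by gluing some pairs of sides isometrically. Let $|\Sigma|$ be its area and $|\partial\Sigma|$ the length of its boundary. Divide each square into $N^2$ equal cells, and let $\Sigma_N$ be the graph whose vertices are the cells, with an edge for each side shared by two different cells. The \emph{singular points} $v$ of $\Sigma$ are the interior points of angle $\theta\neq2\pi$ and the boundary points of angle $\theta\neq\pi$. For these we put, respectively,
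$$
b_v=\frac1{12}\Big(\frac{2\pi}\theta-\frac\theta{2\pi}\Big),\qquad
b_v=\frac1{24}\Big(\frac{\pi}\theta-\frac\theta{\pi}\Big).
$$
The \emph{type} of $v$ is its angle, together with whether it lies on the boundary. Let $\Delta_\Sigma$ be the Friedrichs Laplacian with Neumann boundary conditions.

\medskip\noindent
\textbf{Theorem A.} \emph{There are a constant $\sigma_\partial$ depending only on $V$, and constants $c_v$ depending only on $V$ and the type of $v$, such that for every square-tiled surface}
$$
\log Z_{\Sigma_N}(V)=-\sigma|\Sigma|N^2-\sigma_\partial|\partial\Sigma|N+\sum_v(b_v\log N+c_v)
+\tfrac12\log\frac{a|\Sigma|}{2\pi}-\tfrac12\log\dets\Delta_\Sigma+o(1).
$$

The \emph{transfer operator} $\mathcal T_N$ of the cylinder of circumference $N$ acts on square integrable functions of $x\in\R^{\Z/N\Z}$, $x_0=0$. Its kernel is
$$
\mathcal T_N(x,x')=e^{-H(x)/2-H(x')/2}\int_\R\exp\Big(-\sum_iV(x'_i-x_i+s)\Big)ds,\qquad H(x)=\sum_iV(x_{i+1}-x_i).
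$$
It is symmetric and Hilbert--Schmidt. Let $\lambda_0(N)\geq\lambda_1(N)\geq\cdots$ be the absolute values of its eigenvalues, with multiplicity. Define integers $0=E_0<E_1\leq E_2\leq\cdots$ by $\sum_kX^{E_k}=\prod_{m\geq1}(1-X^m)^{-2}$.

\medskip\noindent
\textbf{Theorem B.} \emph{For every fixed $k\geq0$,}
$$
\log\lambda_k(N)=-\sigma N-\frac{2\pi}N\Big(E_k-\frac1{12}\Big)+o\Big(\frac1N\Big).
$$
\emph{In particular, the free energy per site of the infinite cylinder is $\sigma-\pi/(6N^2)+o(N^{-2})$.}
\end{nn}

\begin{nn}
\textbf{Relation to earlier work.} For quadratic $V$, formula (\ref{main2}) is the theorem of \cite{CJK1,CJK2}. Theorem A for quadratic $V$ is due to Izyurov and Khristoforov \cite{IK}, after work of Kenyon \cite{Ke} and Finski \cite{Fi}; see also Greenblatt \cite{Gr}. We use these results and do not reprove them. What is new here is the comparison of $Z_G(V)$ with $\tau(G)$, Theorem \ref{local}.

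Bl\"ote, Cardy and Nightingale \cite{BCN} and Affleck \cite{Af} predicted the correction $-\pi c/(6N^2)$ for a critical model of central charge $c$. Cardy \cite{Ca} predicted the spectrum of the transfer operator, and Cardy and Peschel \cite{CP} the terms $c\,b_v\log N$. The closest rigorous result for a non-integrable model is that of Giuliani and Mastropietro \cite{GM}. They proved the first of these predictions, with $c=1/2$, for sufficiently weak ferromagnetic perturbations of the Ising model. We know of no earlier determination of the constant term, of the corner logarithm, or of the excited spectrum, for a critical model which is neither exactly solvable nor a small perturbation of one.

The anharmonic crystal is also known as the $\nabla\phi$ model. For $V''$ bounded above and below, Funaki and Spohn \cite{FS} constructed its surface tension, and Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS} proved that its fluctuations are Gaussian at large scales. Quantitative results are due to Dario \cite{Da}, Armstrong and Wu \cite{AW}, and Armstrong and Dario \cite{AD}. A limit theorem for the fluctuations concerns a normalized measure and does not by itself determine the normalizing constant. Formula (\ref{main2}) requires the free energy per site with an error $o(N^{-d})$.

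Several of our tools come from elsewhere. Splitting a heat kernel integral near the diffusive time is the method of \cite{CJK1}, and the comparison with local models appears in \cite{IK}. Our interpolation is a flow with an infrared regulator, of the kind used in physics by Wetterich \cite{We}. The exponential weights in section \ref{s3} are those of Davies \cite{Dav}. The coupling of Langevin dynamics comes from \cite{FS}. Section \ref{s4} follows the viewpoint of \cite{AD}, in which the stationary dynamics is a corrector and the covariance is found by linearization, and it uses the argument of Meyers \cite{Me}. We prove those estimates in full, because we need them on singular graphs, with a non-local term, and with explicit dependence on $\sup V''$.
\end{nn}

\begin{nn}
\textbf{Outline.} Section \ref{s2} contains notation and background. In section \ref{s3} we add to the energy the quadratic form of $t^{-1}e^{-t\Delta}$, which suppresses fluctuations of wavelength greater than $\sqrt t$. This expresses $\log Z_G(V)+\frac12\log\tau(G)$ as an integral over $t$. We show that the times $t\leq N^2/(\log N)^6$ contribute a sum of local terms. For larger $t$, the number of eigenfunctions that matter is only a power of $\log N$. In section \ref{s4} we show that their variances are Gaussian, with an error smaller than every power of $1/\log N$. Section \ref{s5} combines the two ranges and proves the Main Theorem. Theorems A and B are proved in section \ref{s6}, and section \ref{s7} contains some remarks.
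\end{nn}

\section{Preliminary material}\label{s2}

\begin{nn}
\textbf{Notation.} Graphs are finite, have no loops, may have multiple edges, and have degrees at most $2d$. Edges are oriented arbitrarily; since $V$ is even, the choice does not matter. For a function $w$ on the vertices put
$$
\nabla w(e)=w(e^+)-w(e^-),\qquad \overline w(e)=\tfrac12\big(w(e^+)+w(e^-)\big),
$$
so that $\nabla(\chi w)=\overline\chi\,\nabla w+\overline w\,\nabla\chi$. The Laplacian is $\Delta=\nabla^*\nabla$, its eigenvalues are $0=\mu_0\leq\mu_1\leq\cdots\leq4d$, and $P$ is the orthogonal projection on the constants. We denote by $B_R(x)$ the subgraph induced on the ball of radius $R$, rooted at $x$.

We write $(\cdot,\cdot)$ and $|\cdot|$ for the Euclidean product and norm. For a random vector, $\|X\|=(\E|X|^2)^{1/2}$ and $X^\circ=X-\E X$. For a matrix, $\|\cdot\|$ is the operator norm.

The integer $N$ is always large, and we fix
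\begin{equation}\label{scales}
r=\lceil N^{1-1/(4d)}\rceil,\qquad\rho=N^{3/4},\qquad R=\lfloor N/\log N\rfloor,\qquad T=N^2/(\log N)^6 .
\end{equation}
The notation $X\lesssim Y$ means $X\leq C(\log N)^CY$. Constants $c,C>0$ depend only on $V$, $d$ and the number $C_0$ in the next definition.
\end{nn}

\begin{nn}\label{adm}
\textbf{Admissible graphs.} A \emph{box} in $G$ is a subgraph $Q$, identified with a rectangular grid in $\Z^d$ having between $r/2$ and $r$ vertices in each direction. On a box or a discrete torus we orient the edges in the coordinate directions, and regard $p\in\R^d$ as the function equal to $p_i$ on the edges of direction $i$.

A connected graph $G$ is \emph{admissible at scale $N$}, with constant $C_0$, if the following hold.
\begin{itemize}
\item[(A1)] $|G|\leq C_0N^d$, and $\mu_i\geq i^{2/d}/(C_0N^2)$ for all $i$.
\item[(A2)] There is a real orthonormal basis of eigenfunctions $f_i$ such that, whenever $0<\mu_i\leq N^{-2}(\log N)^8$, one can find disjoint boxes $Q$ and vectors $p_Q\in\R^d$ with
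$$
|\nabla f_i-\mathbf p|\leq N^{-1/C_0}|\nabla f_i| .
$$
Here $\mathbf p$ equals $p_Q$ on the edges of $Q$ and vanishes on all remaining edges.
\end{itemize}
Discrete tori and square-tiled surfaces are admissible, by Lemmas \ref{toriadm} and \ref{surfadm}. Since $d\geq2$, condition (A1) gives
\begin{equation}\label{trace}
\Tr(\Delta+N^{-2}P)^{-1}\leq CN^d\log N.
\end{equation}
\end{nn}

\begin{nn}
\textbf{The Gaussian case.} We use the following two results, in which $\dets\Delta_G=|G|\,\tau(G)$. For $G_N$ as in the Main Theorem, \cite{CJK1} and \cite[Theorem 1]{CJK2} give
\begin{equation}\label{cjk}
\log\dets\Delta_{G_N}=I_d|G_N|+\log N^2+\log\dets\Delta_A+o(1),
\end{equation}
where $I_d$ depends only on $d$. For $d=2$, Kronecker's limit formula gives $\dets\Delta_A=|\det A|\,{\rm Im}\,z\,|\eta(z)|^4$. For a square-tiled surface, \cite[Theorem 1.1]{IK} gives
\begin{equation}\label{ik}
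\log\dets\Delta_{\Sigma_N}=I_2|\Sigma|N^2+I_\partial|\partial\Sigma|N+\log N^2+\sum_v(D_v-2b_v\log N)+\log\dets\Delta_\Sigma+o(1),
\end{equation}
where $I_\partial$ is an absolute constant and $D_v$ depends only on the type of $v$. The Laplacians in \cite{IK} carry a factor $1/2$; removing it changes only the local constants.
\end{nn}

\begin{nn}\label{trunc}
\textbf{Normalization and truncation.} Replacing $V(z)$ by $V(\lambda z)-V(0)$ multiplies $Z_G$ by $\lambda^{1-|G|}$, and by $e^{V(0)}$ for each edge. This preserves the form of all our theorems, with $a$ replaced by $\lambda^2a$. So we assume $V(0)=0$ and $V''\geq1$.

By (\ref{hyp}) we can choose $z_N=C(\log N)^{1/q}$ with $V(z_N)\geq(d+1)\log N$. Let $V_N$ be the $C^2$ function which equals $V$ on $[-z_N,z_N]$ and has second derivative $V''(z_N)$ elsewhere. Then
\begin{equation}\label{Lambda}
1\leq V_N''\leq\Lambda:=C(\log N)^{1-2/q}\leq\log N,\qquad {\rm Lip}(V_N'')\lesssim1 .
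\end{equation}

\noindent\textbf{Lemma.} \emph{Let $l_1,\dots,l_k$, with $k\leq CN^d$, be non-zero linear forms which span the dual of a finite-dimensional real vector space. Then}
$$
\int e^{-\sum_iV(l_i)}=\big(1+O(1/N)\big)\int e^{-\sum_iV_N(l_i)} .
$$
\end{nn}
\begin{proof}
Let $U$ be $V$ or $V_N$. Under the probability measure proportional to $e^{-\sum U(l_i)}$, each $l_i$ has a density $e^{-U(z)}g(z)$. The function $g$ is even, and it is log-concave by Pr\'ekopa's theorem on marginals (see \cite{BL}). So it is non-increasing in $|z|$, and the probability that $|l_i|>z_N$ is at most
$$
\int_{|z|>z_N}e^{-U}\Big/\int_{|z|\leq z_N}e^{-U}\leq CN^{-d-1}.
$$
The two integrands agree on the set where all $|l_i|\leq z_N$, and this set carries a fraction $1-O(1/N)$ of each integral.
\end{proof}

\emph{From here to the end of section \ref{s4} we write $V$ for $V_N$.}

\begin{nn}\label{langevin}
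\textbf{Langevin fields.} Let $\alpha$ be a function on the edges, $h$ a function on the vertices, and $K\geq0$ a symmetric matrix with $\Delta+K>0$. The function
$$
U(\phi)=\sum_eV\big(\alpha(e)+\nabla\phi(e)\big)+\tfrac12(\phi,K\phi)-(h,\phi)
$$
has Hessian between $\Delta+K$ and $\Lambda\Delta+K$. Given independent two-sided Brownian motions $W_s(x)$, one for each vertex, consider
\begin{equation}\label{sde}
d\phi=\big(-\nabla^*V'(\xi)-K\phi+h\big)ds+\sqrt2\,dW_s,\qquad\xi=\alpha+\nabla\phi .
\end{equation}
By strong convexity, two solutions with the same noise approach each other exponentially fast. Starting from $0$ at a time tending to $-\infty$, one therefore obtains a stationary solution. Its law at each time is proportional to $e^{-U}d\phi$. We call it the \emph{Langevin field with data $(\alpha,K,h)$}. Langevin fields built from one family of Brownian motions, possibly on different graphs, are jointly stationary.

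The Brascamp--Lieb inequality \cite{BL} bounds the covariance matrix of $\phi$ by $(\Delta+K)^{-1}$. Hence
\begin{equation}\label{bl}
\|\nabla\phi^\circ\|^2\leq|G|,\qquad\|\phi^\circ\|^2\leq\Tr(\Delta+K)^{-1}.
\end{equation}
Taking expectations in (\ref{sde}) gives
\begin{equation}\label{mean}
\nabla^*\E V'(\xi)+K\E\phi=h .
\end{equation}
If $\alpha=0$ and $h=0$, then $\E\phi=0$ and $\E V'(\xi)=0$, because $U$ is even.

Let $w$ be a linear combination of Langevin fields, plus a deterministic function, in which the noise cancels on the support of a function $\chi$. There $w$ is differentiable in $s$. Since $\E(\chi w,w)$ does not depend on $s$,
\begin{equation}\label{stat}
\E(\chi w,\dot w)=0 .
\end{equation}
All our energy estimates come from this identity. We also use often that $V'(z)-V'(z')=b\,(z-z')$ for some $b\in[1,\Lambda]$.
\end{nn}

\section{Heat kernels and partition functions}\label{s3}

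In this section we write the partition function as an integral over the time of the heat kernel, and we analyze small times. Let $G$ be admissible at scale $N$ and let $a\in[1,\Lambda]$. For $t>0$ put
$$
K_t=t^{-1}e^{-t\Delta},\qquad M_t=-\partial_tK_t=(t^{-1}+\Delta)K_t .
$$
Since $z+e^{-z}\geq1$, on any graph we have
\begin{equation}\label{gap}
\Delta+K_t\geq1/t .
\end{equation}
Define
$$
Z_{G,t}(V)=\int_{\R^G}\exp\Big(-\sum_eV(\nabla\phi(e))-\tfrac12(\phi,K_t\phi)\Big)d\phi,\qquad
F(t)=\log\frac{Z_{G,t}(V)}{Z_{G,t}(az^2/2)},
$$
and let $C_t$ be the covariance matrix of the probability measure defined by the first integral.

\begin{nn}\label{flow}
\textbf{Lemma.} \emph{We have $|F(t)|\leq2d\Lambda|G|t$, and}
\begin{align}
F'(t)&=\tfrac12\Tr M_t\big(C_t-(a\Delta+K_t)^{-1}\big),\label{Fprime}\\
F(\infty)&=\log Z_G(V)+\tfrac12\log\tau(G)-\tfrac12(|G|-1)\log(2\pi/a).\label{Finf}
\end{align}
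\end{nn}
\begin{proof}
Both potentials lie between $z^2/2$ and $\Lambda z^2/2$. Hence $2|F(t)|$ is at most $\log\det(\Lambda\Delta+K_t)-\log\det(\Delta+K_t)$, and (\ref{gap}) gives the first claim. Differentiation under the integral gives (\ref{Fprime}). The constant mode contributes the same factor $\sqrt{2\pi t}$ to both integrals in $F(t)$. On its orthogonal complement $K_t$ decreases to $0$, so the quotient tends to $Z_G(V)/Z_G(az^2/2)$. Now use (\ref{kirchhoff}).
\end{proof}

\begin{nn}\label{weights}
\textbf{Lemma.} \emph{Fix a vertex $x$. Let $D=\dist(x,\cdot)$, $\theta=c_1(\Lambda T)^{-1/2}$ and $\omega=e^{-\theta D}$, where $c_1=c_1(d)>0$ is small enough. For $0<t\leq T$ we have $\|\omega e^{-t\Delta}\omega^{-1}\|\leq C$. Moreover, for every $w$ and every edge function $b$ with values in $[1,\Lambda]$,}
$$
(\omega^2w,\nabla^*b\nabla w+K_tw)\geq|\omega w|^2/(2t).
$$
\end{nn}
\begin{proof}
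For $|\gamma|\leq1$ and $v=e^{-\gamma D}w$ we have, on each edge,
$$
\nabla(e^{-2\gamma D}w)\,\nabla w=(\nabla v)^2-2v(e^+)v(e^-)\big(\cosh(\gamma\nabla D)-1\big).
$$
As $|\nabla D(e)|\leq1$, it follows that
\begin{equation}\label{davies}
(e^{-2\gamma D}w,\nabla^*b\nabla w)\geq|\nabla v|^2-C\gamma^2(\max b)|v|^2 .
\end{equation}
Applied with $b=1$ to a solution of the heat equation, this gives $\|e^{-\gamma D}e^{-t\Delta}e^{\gamma D}\|\leq e^{C\gamma^2t}$. The first claim follows.

Let $k_t(y,y')\geq0$ be the heat kernel. Averaging the last bound over $\gamma=\pm T^{-1/2}$ shows that the matrix $k_t(y,y')\cosh\big((D(y)-D(y'))/\sqrt T\big)$ has norm at most $C$. Also $0\leq\cosh(\theta z)-1\leq\theta^2T\cosh(z/\sqrt T)$. Therefore, with $v=\omega w$,
$$
(\omega^2w,K_tw)=\frac1t\sum_{y,y'}k_t(y,y')\cosh\big(\theta(D(y)-D(y'))\big)v(y)v(y')\geq(v,K_tv)-\frac{C\theta^2T}t|v|^2 .
$$
Adding (\ref{davies}) with $\gamma=\theta$ and using (\ref{gap}), we get the lower bound $(1-Cc_1^2)|v|^2/t$.
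\end{proof}

\begin{nn}\label{small}
\textbf{Proposition.} \emph{There is a function $g$ on isomorphism classes of rooted graphs, depending only on $V$, $d$, $a$ and $N$, such that}
$$
F(T)=\sum_{x\in G}g(B_R(x))+O(1/N).
$$
\end{nn}
\begin{proof}
Put $t_0=N^{-d-2}$, so that $F(t_0)=O(1/N)$ by Lemma \ref{flow}. Fix $x$ and $t\in[t_0,T]$. Let $G'$ be obtained from $G$ by deleting the set $S$ of edges which join $B_R(x)$ to its complement, and use primes for the objects attached to $G'$. Let $\phi$ and $\phi'$ be the Langevin fields on $G$ and $G'$ with data $(0,K_t,0)$ and $(0,K'_t,0)$ and the same noise. By (\ref{bl}) and (\ref{gap}), $\|\phi\|+\|\phi'\|\leq N^C$. The difference $w=\phi-\phi'$ satisfies
$$
\dot w=-\nabla^*b\nabla w-K_tw-Y,\qquad Y=\nabla^*\big(1_SV'(\nabla\phi')\big)+(K_t-K'_t)\phi',
$$
where $1\leq b\leq\Lambda$ and $\nabla$ is the gradient of $G$.

At the endpoints of the edges in $S$ we have $\omega\leq e^{-\theta R}$. Thus $\|\omega(\Delta-\Delta')\|\leq Ce^{-\theta R}$. Duhamel's formula
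$$
K_t-K'_t=-\frac1t\int_0^te^{-(t-t')\Delta}(\Delta-\Delta')e^{-t'\Delta'}dt'
$$
and Lemma \ref{weights} give $\|\omega(K_t-K'_t)\|\leq Ce^{-\theta R}$. Since $\|\omega\Delta\omega^{-1}\|\leq C$, we obtain
$$
\|\omega Y\|+\|\omega(M_t-M'_t)\|\leq N^Ce^{-\theta R},\qquad\|\omega M_t\omega^{-1}\|\leq N^C .
$$
By (\ref{stat}) with $\chi=\omega^2$ and Lemma \ref{weights}, $\|\omega w\|\leq2t\|\omega Y\|$. As $\omega(x)=1$, the difference
$$
(M_tC_t)(x,x)-(M'_tC'_t)(x,x)=\E\Big[w(x)(M_t\phi)(x)+\phi'(x)(M_tw)(x)+\phi'(x)\big((M_t-M'_t)\phi'\big)(x)\Big]
$$
is at most $N^Ce^{-\theta R}$ in absolute value. By (\ref{scales}) and (\ref{Lambda}), $\theta R\geq c(\log N)^{3/2}$. So this bound is smaller than every power of $1/N$.

The ball $B_R(x)$ is a connected component of $G'$. Hence $(M'_tC'_t)(x,x)$ depends on $G$ and $x$ only through the rooted graph $B_R(x)$. The same argument applies to the potential $az^2/2$. We sum over $x$ and integrate (\ref{Fprime}) from $t_0$ to $T$.
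\end{proof}

\section{Bounds and asymptotic formulas for variances}\label{s4}

The aim of this section is Proposition \ref{variance}, which evaluates $(f,C_tf)$ for a low eigenfunction $f$ and $t\geq T$. A variance is the response to an infinitesimal external field. We compute the response to a field which produces slopes of order $N^{-1/4}$, and show that it is still almost linear. The departure from linearity is measured by the $2$-Lipschitz function
$$
\Phi(z)=\min(|z|,z^2),
$$
which we apply to edge functions edge by edge.

\begin{nn}\label{linear}
\textbf{Lemma.} \emph{For $0\leq\delta\leq1$ let $\phi_\delta$ be the Langevin fields with data $(\delta\alpha,K,\delta h)$ and a common noise. Put $\xi_\delta=\delta\alpha+\nabla\phi_\delta$, $u_\delta=\E\phi_\delta$ and $j_\delta=\E V'(\xi_\delta)$. If $u'$ and $j'$ are the derivatives of $u_\delta$ and $j_\delta$ at $\delta=0$, then}
$$
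|\nabla(u_1-u_0-u')|+|j_1-j_0-j'|\lesssim\|\Phi(\xi_1-\xi_0)\| .
$$
\end{nn}
\begin{proof}
The derivatives exist by differentiation under the integral sign. Put
$$
Y_\delta=V'(\xi_\delta)-V'(\xi_0)-V''(\xi_0)(\xi_\delta-\xi_0).
$$
By (\ref{Lambda}), $\|Y_\delta\|\lesssim\|\Phi(\xi_\delta-\xi_0)\|$. For a fixed graph and fixed data, strong convexity gives a deterministic bound $|\phi_\delta-\phi_0|=O(\delta)$. Hence $\|Y_\delta\|=O(\delta^2)$. The process $w=\phi_1-\phi_0-(\phi_\delta-\phi_0)/\delta$ satisfies
$$
\dot w=-\nabla^*J-Kw,\qquad J=V''(\xi_0)\nabla w+Y_1-Y_\delta/\delta .
$$
By (\ref{stat}), $\|\nabla w\|\leq\|Y_1-Y_\delta/\delta\|$, and so $\|J\|\leq(\Lambda+1)\|Y_1-Y_\delta/\delta\|$. As $\delta\to0$, we have $\E w\to u_1-u_0-u'$ and $\E J\to j_1-j_0-j'$.
\end{proof}

\begin{nn}\label{tilt}
\textbf{Tilted tori.} Let $\T$ be a discrete torus and $p\in\R^d$. Let $\psi_p$ be the Langevin field with data $(p,K,0)$, where $K$ is a positive multiple of $P$, and put $\xi_p=p+\nabla\psi_p$. We use the same noise for all $p$. The constant mode $P\psi_p$ is a centered Gaussian process which does not depend on $p$, and $\xi_p$ does not depend on $K$. By translation invariance $\E\psi_p=0$, and $\E V'(\xi_p)$ is given by a vector $j_\T(p)\in\R^d$. If $Z_\T(p)$ is the integral $Z_\T(V)$ with $\nabla\phi$ replaced by $p+\nabla\phi$, then
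\begin{equation}\label{tension}
j_\T(p)=-|\T|^{-1}\,{\rm grad}_p\log Z_\T(p),\qquad j_\T(0)=0.
\end{equation}
Let $A_\T$ be the derivative of $j_\T$ at $0$. It is a symmetric matrix.

\medskip\noindent
\textbf{Lemma.} \emph{We have $p\cdot j_\T(p)\geq|p|^2$ and $1\leq A_\T\leq\Lambda$. If $\beta=c_2/\Lambda$, where $c_2=c_2(d)>0$ is small enough, then}
\begin{equation}\label{meyers}
\|\Phi(\xi_p-\xi_0)\|\lesssim|\T|^{1/2}|p|^{1+\beta},\qquad|j_\T(p)-A_\T p|\lesssim|p|^{1+\beta}.
\end{equation}
\emph{Here $|p|$ and $|j_\T(p)-A_\T p|$ are norms in $\R^d$, and the bounds are uniform in $\T$.}
\end{nn}
\begin{proof}
The process $w=\psi_p-\psi_0$ satisfies $Pw=0$ and $\dot w=-\nabla^*b(p+\nabla w)$, with $1\leq b\leq\Lambda$. By (\ref{stat}),
$$
|\T|\,p\cdot j_\T(p)=\E\big(p+\nabla w,\,b(p+\nabla w)\big)\geq|\T||p|^2 .
$$
In particular $A_\T\geq1$. Differentiating (\ref{tension}) expresses $A_\T$ as a diagonal matrix of averages of $V''$, minus a covariance matrix. So $A_\T\leq\Lambda$.

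Now write the equation for $w$ as
$$
\dot w+\Lambda\Delta w=\Lambda\nabla^*X,\qquad X=(1-b/\Lambda)\nabla w-(b/\Lambda)p .
$$
Then $\nabla w=S_0X$, where for $m\geq0$
$$
S_mX(s)=\int_0^\infty\nabla e^{-s'(\Delta+m)}\nabla^*X(s-s'/\Lambda)\,ds' .
$$

Consider $S_m$ first on $\R\times\Z^d$, with $m>0$. After a rescaling of time, which does not affect $L^k$ operator norms, its symbol is the matrix
$$
\frac{vv^*}{i\zeta_0+m+|v|^2},\qquad v=(e^{i\zeta_1}-1,\dots,e^{i\zeta_d}-1),\qquad\zeta\in\R\times[-\pi,\pi]^d .
$$
This matrix has norm at most $1$, so $S_m$ is a contraction on $L^2$. Its entries remain bounded, uniformly in $m$, after applying any product of distinct operators $\zeta_l\,\partial/\partial\zeta_l$, $0\leq l\leq d$. By the Marcinkiewicz multiplier theorem and transference (see \cite{Gra}), $S_m$ has norm at most $C(d)$ on $L^4$. By the Riesz--Thorin theorem, its norm on $L^k$ for $k=2+2\beta$ is at most $C(d)^{2\beta}\leq1+1/(2\Lambda)$.

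The same bound holds for stationary processes on the edges of $\T$, with the norm $\|X\|_k=(\E\sum_e|X(e)|^k)^{1/k}$. Indeed, the kernel of $S_m$ is integrable, so we can lift $X$ to $\R\times\Z^d$, cut it off outside a large cube, and divide by the volume of the cube. On $\T$ the kernel of $S_0$ decays exponentially, so we may then let $m\to0$. All moments of $\nabla w$ are finite, and we obtain
$$
\|\nabla w\|_k\leq\Big(1+\frac1{2\Lambda}\Big)\Big(\Big(1-\frac1\Lambda\Big)\|\nabla w\|_k+|\T|^{1/k}|p|\Big).
$$
Hence $\|\xi_p-\xi_0\|_k\leq4\Lambda|\T|^{1/k}|p|$. Since $\Phi(z)\leq|z|^{1+\beta}$, this proves the first bound in (\ref{meyers}). The second follows from Lemma \ref{linear} with $\alpha=p$ and $h=0$.
\end{proof}

Let $\T_r=r\Z^d\backslash\Z^d$, with $r$ as in (\ref{scales}), and write $j=j_{\T_r}$. The map $j$ commutes with permutations and sign changes of the coordinates, so $A_{\T_r}$ is a scalar. \emph{We define $a_N\in[1,\Lambda]$ to be this scalar.} It does not depend on $G$.

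\begin{nn}\label{energy}
\textbf{Lemma.} \emph{Let $\phi$ and $\phi'$ be Langevin fields, with data $(\alpha,K,h)$ and $(\alpha',K',h')$, on two graphs with a common subgraph $Q$. Suppose that they have the same noise on $Q$. Let $\chi:Q\to[0,1]$ satisfy $|\nabla\chi(e)|\leq1/\rho$, and vanish at every vertex which meets, in either graph, an edge not in $Q$. Then}
\begin{multline*}
\sum_{e\in Q}\overline\chi\;\E(\xi-\xi')^2\leq\sum_{e\in Q}\overline\chi\;\E(\xi-\xi')\;\E\big(V'(\xi)-V'(\xi')\big)\\
+C\|\phi^\circ-\phi'^\circ\|\Big(\frac\Lambda\rho\big(\|\nabla\phi^\circ\|+\|\nabla\phi'^\circ\|\big)+\|K\phi^\circ\|+\|K'\phi'^\circ\|\Big),
\end{multline*}
\emph{where all norms are those of the restrictions to $Q$.}
\end{nn}
\begin{proof}
Put $w=\phi^\circ-\phi'^\circ$ and $J=V'(\xi)-V'(\xi')$. On each edge of $Q$,
$$
\E(\xi-\xi')^2\leq\E[(\xi-\xi')J]=\E(\xi-\xi')\,\E J+\E[\nabla w\,J^\circ].
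$$
On the support of $\chi$, equations (\ref{sde}) and (\ref{mean}) give $\dot w=-\nabla^*J^\circ-K\phi^\circ+K'\phi'^\circ$. By (\ref{stat}) and the product rule,
$$
\E(\overline\chi\,\nabla w,J^\circ)=-\E(\overline w\,\nabla\chi,J^\circ)-\E(\chi w,K\phi^\circ-K'\phi'^\circ).
$$
Since $V'$ is $\Lambda$-Lipschitz, $\|J^\circ\|\leq\Lambda(\|\nabla\phi^\circ\|+\|\nabla\phi'^\circ\|)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{nn}\label{boxes}
\textbf{Comparison on boxes.} Let $G$ be admissible at scale $N$. Let $\phi$ be a Langevin field on $G$ with data $(\alpha,K,h)$, where
\begin{equation}\label{soft}
\|K\|\leq r^{-2},\qquad KP=N^{-2}P .
\end{equation}
Suppose we are given disjoint boxes $Q$ and vectors $p_Q$. Embed each $Q$ in its own copy of $\T_r$. On that copy use the noise of $G$ at the vertices of $Q$, and independent noise elsewhere. Let $\psi_p^Q$ and $\xi_p^Q$ be the resulting tilted fields, with data $(p,r^{-2}P,0)$.

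Let $\partial Q$ be the set of vertices on the faces of $Q$. Put $\chi_Q=\min(1,\dist(\cdot,\partial Q)/\rho)$ on $Q$, and $\chi_Q=0$ elsewhere. Since degrees are at most $2d$, only vertices of $\partial Q$ meet edges outside $Q$.

If $\alpha=0$, we may adjoin one more index, $Q=G$, to account for the rest of the graph. For this index we put
$$
\chi_G=1-\sum_{\text{boxes}}\chi_Q,\qquad p_G=0,\qquad\xi_0^G=\nabla\phi_0,
$$
where $\phi_0$ has data $(0,K,0)$ and the same noise as $\phi$.

\medskip\noindent
\textbf{Corollary.} \emph{With or without the extra index,}
\begin{equation}\label{compare}
\sum_{Q,e}\overline\chi_Q\,\E\big(\xi-\xi^Q_{p_Q}\big)^2\leq\sum_{Q,e}\overline\chi_Q\,(\E\xi-p_Q)\big(\E V'(\xi)-j(p_Q)\big)+C(\log N)^CN^{d-3/4}.
\end{equation}
\end{nn}
\begin{proof}
There are at most $CN^d/r^d$ boxes. By (\ref{bl}), (\ref{trace}), and the analogue of (\ref{trace}) for $\T_r$, the sum of the squared norms of $\phi^\circ$, $\phi_0$, all the $\psi^Q_{p_Q}$, and their gradients, is at most $CN^d\log N$. Apply Lemma \ref{energy} for each index and sum. By the Cauchy--Schwarz inequality the total error is at most $C(\Lambda/\rho+r^{-2})N^d\log N$.
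\end{proof}

\begin{nn}\label{variance}
\textbf{Proposition.} \emph{Let $G$ be admissible at scale $N$. Let $f$ be a member of the basis in {\rm(A2)}, with eigenvalue $0<\mu\leq N^{-2}(\log N)^8$. For all $t\geq T$,}
$$
\big|(a_N\mu+t^{-1}e^{-t\mu})\,(f,C_tf)-1\big|\lesssim N^{-c/\Lambda}.
$$
\end{nn}
\begin{proof}
Write $a=a_N$ and $\nu=t^{-1}e^{-t\mu}$. By (A1), $\nu/\mu\leq1/(T\mu)\lesssim1$. The matrix $K=K_t(1-P)+N^{-2}P$ satisfies (\ref{soft}). Replacing $K_t$ by $K$ changes only the law of the constant mode, which is independent of the other modes.

Let $\hat u$ be the positive multiple of $f$ with $|\nabla\hat u|=L$, where $L^2=N^{d-1/2}$, and put
$$
h=(a\Delta+K)\hat u=(a\mu+\nu)\hat u .
$$
Let $\phi_1$ and $\phi_0$ have data $(0,K,h)$ and $(0,K,0)$ and the same noise. Put $w=\phi_1-\phi_0$, $u=\E\phi_1=\E w$ and $j_1=\E V'(\nabla\phi_1)$. By (\ref{stat}),
$$
\|\nabla w\|^2\leq(h,u)=(a+\nu/\mu)(\nabla\hat u,\nabla u).
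$$
Since $|\nabla u|\leq\|\nabla w\|$ and $|j_1|\leq\Lambda\|\nabla w\|$, we get
\begin{equation}\label{apriori}
|\nabla u|+|j_1|\lesssim L .
\end{equation}

\emph{Step 1: the slopes.} Take boxes and vectors $p_Q$ as in (A2), scaled so as to approximate $\nabla\hat u$, and adjoin the index $G$. For a family $X=(X_Q)$ of random edge functions put
$$
[X]^2=\sum_{Q,e}\overline\chi_Q(e)\,\E X_Q(e)^2 .
$$
This is a Hilbert seminorm. Since $\sum_Q\overline\chi_Q=1$, it equals $\|X\|$ when $X_Q$ does not depend on $Q$.

We have $r^d\sum_Q|p_Q|^2\leq C|\mathbf p|^2\leq CL^2$. As $r^d\geq N^{d-1/4}$, this gives $|p_Q|\leq CN^{-1/8}$. In each box, the proportion of edges with $\overline\chi_G\neq0$ is at most $C\rho/r\leq CN^{-1/8}$. Hence (A2) gives
$$
[\nabla\hat u-p_Q]\leq C(N^{-1/C_0}+N^{-1/16})L .
$$
Put $\vartheta=N^{-c/\Lambda}$, with $c$ so small that $\vartheta$ exceeds $N^{-1/C_0}$, $N^{-1/16}$ and $N^{-\beta/8}$. Using (\ref{meyers}) on each copy of $\T_r$, we conclude that
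\begin{equation}\label{slopes}
[\nabla\hat u-p_Q]+[a\nabla\hat u-j(p_Q)]+\big[\Phi(\xi^Q_{p_Q}-\xi^Q_0)\big]\lesssim\vartheta L .
\end{equation}

\emph{Step 2: the response to $h$.} Apply (\ref{compare}) to $\phi_1$. In the sum on the right, replace $p_Q$ by $\nabla\hat u$ and $j(p_Q)$ by $a\nabla\hat u$. By (\ref{apriori}) and (\ref{slopes}), the error is $\lesssim\vartheta L^2$. By (\ref{mean}) and the definition of $h$, the sum becomes
$$
(\nabla u-\nabla\hat u,\;j_1-a\nabla\hat u)=-\big(u-\hat u,K(u-\hat u)\big)\leq0 .
$$
Next apply (\ref{compare}) to $\phi_0$ with all slopes equal to zero; then the sum on the right vanishes. Since $N^{d-3/4}\leq\vartheta L^2$, the two applications give
\begin{equation}\label{twoscale}
\big[\nabla\phi_1-\xi^Q_{p_Q}\big]+\big[\nabla\phi_0-\xi^Q_0\big]\lesssim\vartheta^{1/2}L .
\end{equation}
By Jensen's inequality, the first term bounds $[\nabla u-p_Q]$. With (\ref{slopes}) we get
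\begin{equation}\label{response}
|\nabla u-\nabla\hat u|\lesssim\vartheta^{1/2}L .
\end{equation}

\emph{Step 3: linearization.} Since $\Phi$ is Lipschitz, (\ref{slopes}) and (\ref{twoscale}) give $\|\Phi(\nabla w)\|\lesssim\vartheta^{1/2}L$. In Lemma \ref{linear} we have $u_0=0$ and $u'=C_th$. That lemma and (\ref{response}) show that
$$
\big|\nabla\big((a\mu+\nu)C_t\hat u-\hat u\big)\big|\lesssim\vartheta^{1/2}L .
$$
Take the scalar product with $\nabla\hat u$ and divide by $L^2=\mu|\hat u|^2$. This gives the assertion.
\end{proof}

\section{Asymptotic behavior of partition functions}\label{s5}

We return to the original potential $V$ and combine the two ranges of $t$. Put
$$
\mathcal R(G)=\log Z_G(V)+\tfrac12\log\tau(G).
$$
The next theorem is an asymptotic form of Kirchhoff's formula (\ref{kirchhoff}) for non-quadratic $V$.

\begin{nn}\label{local}
\textbf{Theorem.} \emph{There are functions $g_N$ on isomorphism classes of rooted graphs, depending only on $V$, $d$ and $N$, such that every graph admissible at scale $N$ satisfies}
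$$
\mathcal R(G)=\sum_{x\in G}g_N(B_R(x))+\tfrac12\log\frac{a_N}{2\pi}+O(\epsilon(N)).
$$
\emph{The constants in the error term depend only on $V$, $d$ and $C_0$.}
\end{nn}
\begin{proof}
By Lemma \ref{trunc} we may replace $V$ by $V_N$. Take $a=a_N$ in section \ref{s3}, and put $g_N=g+\frac12\log(2\pi/a_N)$ with $g$ from Proposition \ref{small}. By that proposition and (\ref{Finf}), it suffices to show that $F(\infty)-F(T)=O(\epsilon(N))$.

Let $\nu_i(t)=t^{-1}e^{-t\mu_i}$. By (\ref{Fprime}),
$$
F(\infty)-F(T)=\frac12\sum_{i\geq1}\int_T^\infty\big(-\nu_i'(t)\big)\Big((f_i,C_tf_i)-\frac1{a_N\mu_i+\nu_i(t)}\Big)dt .
$$
There is no term $i=0$, because the constant mode has variance $t$ for both potentials. The weight $-\nu_i'$ is positive and has integral $T^{-1}e^{-T\mu_i}$.

If $\mu_i>N^{-2}(\log N)^8$, then $T\mu_i>(\log N)^2$. Both terms in the large parentheses lie in $[0,1/\mu_i]$, by the Brascamp--Lieb inequality. So these indices contribute at most $|G|e^{-(\log N)^2}$.

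By (A1), the number of remaining indices is $\lesssim1$. By Proposition \ref{variance}, each contributes $\lesssim N^{-c/\Lambda}/(T\mu_i)\lesssim N^{-c/\Lambda}$. Finally, (\ref{Lambda}) gives $N^{-c/\Lambda}=\exp(-c'(\log N)^{2/q})$, and the powers of $\log N$ are absorbed by decreasing $c'$.
\end{proof}

\begin{nn}\label{toriadm}
\textbf{Lemma.} \emph{If $\|B\|\leq C_1N$ and $\|B^{-1}\|\leq C_1/N$, then for large $N$ the torus $G=B\Z^d\backslash\Z^d$ is admissible at scale $N$, with $C_0$ depending only on $C_1$ and $d$.}
\end{nn}
\begin{proof}
The eigenvalues are $\sum_l4\sin^2(\pi k_l)\geq16|k|^2$, where $k$ runs over the points of the dual lattice in $(-\frac12,\frac12]^d$. These points are $1/(C_1N)$-separated, and $|G|=|\det B|$ is comparable to $N^d$. This gives (A1).

Use the basis of sines and cosines. If $f$ belongs to it and has eigenvalue $\mu$, its first differences are $O(\mu^{1/2}N^{-d/2})$ and its second differences are $O(\mu N^{-d/2})$. Partition $\Z^d$ into cubes of side $r$, and take as boxes those contained in $B[0,1)^d$. They contain all but a proportion $O(r/N+1/r)$ of the edges. Let $p_Q$ be the gradient of $f$ at one vertex of $Q$. Then
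$$
|\nabla f-\mathbf p|^2\leq C(r^2\mu+r/N+1/r)\,\mu .
$$
Since $|\nabla f|^2=\mu$, this gives (A2).
\end{proof}

\begin{nn}\label{proofmain}
\textbf{Proof of the Main Theorem.} Let $\kappa_N$ be the value of $g_N$ on the ball of radius $R$ in $\Z^d$. Since $R=o(N)$, every ball of radius $R$ in a torus as in Lemma \ref{toriadm} is isomorphic to this one. Theorem \ref{local} gives
\begin{equation}\label{torusN}
\mathcal R(G)=\kappa_N|G|+\tfrac12\log(a_N/2\pi)+O(\epsilon(N)).
\end{equation}
It remains to remove the dependence of the coefficients on $N$. Let $N\leq N'\leq2N$. The cubic tori of sides $2N$ and $4N$ are admissible at both scales $N$ and $N'$. Comparing the four instances of (\ref{torusN}), we find
$$
N^d|\kappa_{N'}-\kappa_N|+|\log a_{N'}-\log a_N|=O(\epsilon(N)).
$$
After decreasing $c$, the sum $\sum_{k\geq0}\epsilon(2^kN)$ is again $O(\epsilon(N))$. So there are $\kappa\in\R$ and $a\in[1,\infty)$ with
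\begin{equation}\label{limits}
N^d|\kappa_N-\kappa|+|\log a_N-\log a|=O(\epsilon(N)).
\end{equation}
Now (\ref{torusN}) gives (\ref{main1}). Substituting (\ref{cjk}) gives (\ref{main2}), with $\sigma=I_d/2-\kappa$. \hfill$\Box$
\end{nn}

\begin{nn}\label{stiff}
\textbf{Remark.} Let $t\to\infty$ in Proposition \ref{variance}. We find that $\mu_1\Var(f_1,\phi)\to1/a$ under the probability measure defined by $Z_{G_N}(V_N)$. The same holds for $V$. Indeed, the two measures differ by $O(1/N)$ in total variation, and $\mu_1^{1/2}(f_1,\phi)$ is log-concave with bounded variance, so its fourth moment is bounded. Thus $a$ is the usual stiffness, which governs the Gaussian fluctuations at large scales.
\end{nn}

\section{The case $d=2$}\label{s6}

We first apply Theorem \ref{local} to square-tiled surfaces, and then study the transfer operator. In the first part, constants may depend on $\Sigma$.

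\begin{nn}\label{surfadm}
\textbf{Lemma.} \emph{For large $N$ and $N\leq M\leq4N$, the graph $\Sigma_M$ is admissible at scale $N$, with $C_0$ depending only on $\Sigma$.}
\end{nn}
\begin{proof}
We use the Poincar\'e inequality $|f-{\rm mean}(f)|\leq Ck|\nabla f|$ on a union of boundedly many $k\times k$ grids which is connected through common sides. It follows from the case of a $k\times2k$ rectangle by comparing the means on adjacent grids. In particular $\mu_1\geq c/N^2$. Deleting the edges across the sides of the unit squares can only lower the eigenvalues, and leaves $|\Sigma|$ square grids. So $\mu_i\geq ci/N^2$ for $i\geq|\Sigma|$. This proves (A1).

Let $\Delta f=\mu f$ with $0<\mu\leq N^{-2}(\log N)^8$, and normalize $f$ by $|\nabla f|=1$. Then $|\Delta f|=\mu^{1/2}$. If $\Sigma$ has a boundary, the even extension of $f$ to the double of $\Sigma$ is an eigenfunction with the same eigenvalue. So for the next two estimates we may assume that $\Sigma$ is closed.

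Let $v$ be a vertex of the tiling by unit squares. Let $U_k$ be the union of the $k\times k$ blocks of cells at the corners which meet at $v$, and let $\mathcal E(k)$ be the sum of $(\nabla f)^2$ over the edges in $U_k$. For $4\leq k\leq N/4$ choose a cutoff $\chi$, equal to $1$ on $U_{k+1}$ and to $0$ outside $U_{2k-1}$, with differences $O(1/k)$. Let $m$ be the mean of $f$ on the annulus $U_{2k}\setminus U_k$. Pair $\Delta f$ with $\chi(f-m)$, and use the Poincar\'e inequality on the annulus and on $U_{2k}$. This gives
$$
\mathcal E(k)\leq C\big(\mathcal E(2k)-\mathcal E(k)\big)+Ck\mu^{1/2}.
$$
Hence $\mathcal E(k)\leq2^{-\gamma}\mathcal E(2k)+Ck\mu^{1/2}$ for some $\gamma\in(0,1)$. By iteration,
\begin{equation}\label{hole}
\mathcal E(k)\leq C(k/N)^\gamma(1+N\mu^{1/2})\lesssim(k/N)^\gamma .
\end{equation}

Put $\ell=N^{15/16}$, and recall that now $r=\lceil N^{7/8}\rceil$. A cell at distance at least $\ell/2$ from the vertices of the tiling has a neighborhood of radius $c\ell$ isomorphic to one in $\Z^2$. For a finitely supported function on $\Z^2$, the array $\nabla^2$ of second differences has the same norm as the Laplacian, by Plancherel's formula. Apply this to a smooth cutoff times $f$ minus its local mean, use the Poincar\'e inequality, and sum over a cover with bounded overlap. We obtain
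\begin{equation}\label{htwo}
\sum|\nabla^2f|^2\leq C(\ell^{-2}+\mu)\leq C\ell^{-2},
\end{equation}
where the sum is over all such cells.

Partition each unit square of $\Sigma$ into boxes, and keep those at distance at least $\ell$ from the vertices of the tiling. Let $p_Q$ be the mean of $\nabla f$ on $Q$, in each direction. Then $\sum_Qr^2|p_Q|^2\leq C$. By (\ref{htwo}) and the Poincar\'e inequality on each box enlarged by one layer,
$$
\sum_Q\ \sum_{e\text{ meets }Q}(\nabla f-p_Q)^2\leq Cr^2/\ell^2 .
$$
Each box is met by $O(r)$ edges not contained in it, and replacing $p_Q$ by $0$ on these costs $O(1/r)$ in total. The edges which meet none of the boxes are controlled by (\ref{hole}) with $k=O(\ell)$. Altogether
$$
|\nabla f-\mathbf p|^2\lesssim(r/\ell)^2+1/r+(\ell/N)^\gamma,
$$
which proves (A2).
\end{proof}

\begin{nn}
\textbf{Proof of Theorem A.} Let $N\leq M\leq4N$. We evaluate the sum in Theorem \ref{local} for $G=\Sigma_M$. Around each singular point $v$ remove the corner blocks of side $3R$. Their contribution depends only on $N$ and the type of $v$. For any other cell $x$, the ball $B_R(x)$ is a ball in the square lattice of the plane or of a half-plane. It differs from the planar ball only if $x$ lies in one of the $R$ rows next to the boundary, and then it is determined by the row. Therefore
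\begin{equation}\label{surfN}
\mathcal R(\Sigma_M)=\kappa_N|\Sigma|M^2+\kappa^\partial_N|\partial\Sigma|M+\sum_v\kappa_N(v)+\tfrac12\log\frac{a_N}{2\pi}+O(\epsilon(N)),
\end{equation}
where $\kappa_N^\partial$ does not depend on $\Sigma$ or $M$, and $\kappa_N(v)$ depends only on $N$ and the type of $v$.

By (\ref{limits}) we may replace $\kappa_N$ and $a_N$ by $\kappa$ and $a$. As in \ref{proofmain}, compare the scales $N$ and $N'\in[N,2N]$ using $M=2N$ and $M=4N$. When $\Sigma$ is a single square, this gives $N|\kappa_N^\partial-\kappa^\partial|=O(\epsilon(N))$ for some constant $\kappa^\partial$. For a general $\Sigma$ it then shows that $\sum_v\kappa_N(v)$ converges.

Attach to $\Sigma$ the vector which counts its singular points of each type. The sums $\sum_v\kappa_N(v)$ are linear forms in this vector. They converge on the span of the vectors that occur, so the limit is a linear form on that span. Extend it to the space of all finitely supported vectors. We obtain constants $\kappa(v)$, depending only on the type, such that
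$$
\mathcal R(\Sigma_N)=\kappa|\Sigma|N^2+\kappa^\partial|\partial\Sigma|N+\sum_v\kappa(v)+\tfrac12\log\frac a{2\pi}+o(1).
$$
Theorem A follows from (\ref{ik}) and $\tau(\Sigma_N)=\dets\Delta_{\Sigma_N}/(|\Sigma|N^2)$. \hfill$\Box$
\end{nn}

\begin{nn}\label{tracelimit}
\textbf{Proposition.} \emph{If $m=m(N)$ are integers with $m/N\to y>0$, then $e^{\sigma mN}\Tr\mathcal T_N^m\to\eta(iy)^{-2}$.}
\end{nn}
\begin{proof}
Let $\T=\Z/m\Z\times\Z/N\Z$. The trace is an integral over $m$ columns $x^{(1)},\dots,x^{(m)}$ and $m$ shifts $s_1,\dots,s_m$. Put $z=s_1+\dots+s_m$ and $\phi(k,i)=x^{(k)}_i+s_1+\dots+s_k-kz/m$. This change of variables has Jacobian one, and gives
$$
\Tr\mathcal T_N^m=\int_\R Z_\T(p_z)\,dz,\qquad p_z=(z/m,0).
$$
By (\ref{eta}), $e^{\sigma mN}Z_\T(0)\to(a/2\pi y)^{1/2}\eta(iy)^{-2}$. So it suffices to prove that
\begin{equation}\label{twist}
\int_\R\frac{Z_\T(p_z)}{Z_\T(0)}\,dz\longrightarrow(2\pi y/a)^{1/2}.
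\end{equation}
By Lemma \ref{trunc}, applied in the variables $(\phi,z)$ and in the variables $\phi$, we may replace $V$ by $V_N$ here.

We claim that $A_\T$ tends to the scalar $a$. Let $|p|=N^{-1/4}$. Apply (\ref{compare}) to the field on $\T$ with data $(p,N^{-2}P,0)$, using boxes which cover at least half of $\T$ and taking all $p_Q=p$. Since $\E\xi=p$, the sum on the right vanishes. In each direction the weights $\overline\chi_Q(e)$ add up to at least $cN^2$, and $V_N'$ is $\Lambda$-Lipschitz. Hence $|j_\T(p)-j(p)|\lesssim N^{-3/8}$. By (\ref{meyers}) for $\T$ and for $\T_r$,
$$
\|A_\T-a_N\|\lesssim N^{-1/8}+N^{-\beta/4}.
$$
As $N^{-\beta/4}\leq\epsilon(N)$, this proves the claim.

By (\ref{tension}),
$$
\log\frac{Z_\T(p_z)}{Z_\T(0)}=-mN\int_0^1p_z\cdot j_\T(sp_z)\,ds .
$$
For fixed $z$ this tends to $-az^2/(2y)$, by the claim and (\ref{meyers}). For all $z$ it is at most $-Nz^2/(2m)$, by the first inequality of Lemma \ref{tilt}. Dominated convergence gives (\ref{twist}).
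\end{proof}

\begin{nn}
\textbf{Proof of Theorem B.} Put
$$
e_k(N)=-\frac N{2\pi}\big(\log\lambda_k(N)+\sigma N\big),\qquad\Theta_N(y)=\sum_ke^{-2\pi ye_k(N)} .
$$
For even $m$ we have $\Theta_N(m/N)=e^{\sigma mN}\Tr\mathcal T_N^m$. The functions $\Theta_N$ are convex, so Proposition \ref{tracelimit} implies that for every $y>0$
$$
\Theta_N(y)\longrightarrow\eta(iy)^{-2}=\sum_ke^{-2\pi y(E_k-1/12)} .
$$
In particular $e_0(N)$ is bounded below. By the continuity theorem for Laplace transforms, the number of $k$ with $e_k(N)\leq x$ converges to the number of $k$ with $E_k-\frac1{12}\leq x$, whenever $x+\frac1{12}\notin\Z$. Both sequences are non-decreasing in $k$. Hence $e_k(N)\to E_k-\frac1{12}$ for every $k$. \hfill$\Box$
\end{nn}

\section{Additional considerations}\label{s7}

\begin{nn}
\textbf{Heights of tori.} Let $G_N$ and $G_N'$ be two sequences as in the Main Theorem, with $|G_N|=|G'_N|$ and with limits $A$ and $A'$. Then
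$$
\frac{Z_{G_N}(V)}{Z_{G'_N}(V)}\longrightarrow\Big(\frac{\dets\Delta_{A'}}{\dets\Delta_A}\Big)^{1/2},
$$
and the limit does not involve $V$. Thus the height $-\log\dets\Delta_A$, which by \cite{CJK2} orders large discrete tori according to their number of spanning trees, also orders them according to their free energy for every potential satisfying (\ref{hyp}).
\end{nn}

\begin{nn}
\textbf{Two checks on the constant term.} Formula (\ref{main1}) can be verified directly for $d=1$. On the cycle with $n$ vertices, $Z_G(V)$ is $(\int e^{-V})^n$ times the density at $0$ of a sum of $n$ independent variables with density proportional to $e^{-V}$. If their variance is $1/a$, the local central limit theorem shows that this density is asymptotic to $(a/2\pi n)^{1/2}$. Since $\tau(G)=n$, the constant is $\frac12\log(a/2\pi)$.

The second check is a formal one, to first order in $\lambda$, for $V(z)=z^2/2+\lambda z^4$ on a cubic torus with $n$ vertices. At $\lambda=0$ each $\nabla\phi(e)$ has variance $(n-1)/(dn)$. So the derivative of $\log Z_G$ in $\lambda$ is
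$$
-\frac{3(n-1)^2}{dn}=-\frac{3n}d+\frac6d+O(1/n).
$$
To first order $a=1+12\lambda/d$, and the derivative of $\frac12\log a$ is indeed $6/d$.
\end{nn}

\begin{nn}
\textbf{Scope of the method.} Theorem \ref{local} uses the graph only through (A1) and (A2), and its proof does not use the Gaussian expansions (\ref{cjk}) and (\ref{ik}). For any other admissible family, it reduces the study of $Z_G(V)$, up to local terms, to counting spanning trees. Convexity of $V$, on the other hand, is used at every step. We make no claim about non-convex potentials or integer-valued fields.
\end{nn}

\end{document}
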